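\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Scalar curvature compactification]{Scalar curvature compactification and Gromov's non-compact domination conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a complete non-compact manifold of dimension $n\geq 2$ with scalar curvature $R_g>\sigma$, where $\sigma$ is any real number. We show that every compact subset of $M$ embeds isometrically in a closed $n$-manifold with scalar curvature greater than $\sigma$. The closed manifold is the double of a compact domain in $M$. There is no assumption on the dimension, on spin structures or on the ends. This proves Gromov's non-compact domination conjecture. It also shows that for $n\geq5$, a compact oriented manifold whose interior has a complete metric of positive scalar curvature has a double of positive scalar curvature. The proof uses capillary functionals whose prescribed data vary from point to point.
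\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed connected oriented $n$-manifold, and let $M$ be a connected oriented $n$-manifold which need not be compact. A continuous map $f:M\to X$ that is locally constant outside a compact set has a degree $d$, and we then say that $M$ \emph{dominates $X$ with degree $d$}. For instance, a connected sum $X\#Y$ dominates $X$ with degree one, whatever the ends of $Y$ look like. Gromov \cite[Section 4.7]{Gr} proposed that the ends never help to produce positive scalar curvature.

\begin{conjecture}[Non-compact domination]\label{conj}
If no closed manifold of positive scalar curvature dominates $X$ with degree one, then no complete manifold of positive scalar curvature does.
\end{conjecture}

Completeness is essential, since every open manifold of dimension at least two has an incomplete metric of positive scalar curvature.

The conclusion is known for several classes of $X$. Chodosh and Li \cite{CL} ruled out complete metrics of positive scalar curvature on $T^n\#Y$ for $n\leq7$; the related positive mass theorem with arbitrary ends is due to Lesourd, Unger and Yau \cite{LUY}. Chen \cite{Ch} replaced the torus by a Schoen--Yau--Schick manifold, and Chen, Chu and Zhu \cite{CCZ} treated aspherical $X$ for $n\leq5$. For spin $Y$, Dirac operators apply to enlargeable $X$ by Wang and Zhang \cite{WZ}, and to area enlargeable $X$ by Liu \cite{Liu}. Bi and Zhu \cite{BZ} handled enlargeable targets in all dimensions without a spin assumption. See also \cite{Chow,GZ} for recent results on complete manifolds. Each of these works adapts one particular obstruction to the non-compact setting. Conjecture \ref{conj} gives no reason why closed dominations fail to exist, so a proof has to construct a closed manifold from a complete one.

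We give such a construction. It leaves the metric unchanged on any given compact set, and it works for every lower bound. We write $D\Omega$ for the double of a compact manifold $\Omega$ with boundary.

\begin{theorem}\label{main}
Let $(M^n,g)$, $n\geq2$, be a connected complete non-compact manifold with $R_g>\sigma$, where $\sigma\in\R$, and let $K\subset M$ be compact. Then there are a smooth compact connected domain $\Omega\subset M$, containing $K$ in its interior, and a smooth metric $g'$ on $\Omega$ such that
\[
g'=g \text{ near } K,\qquad R_{g'}>\sigma \text{ on }\Omega,\qquad H_{g'}>0\text{ on }\partial\Omega .
\]
Consequently $D\Omega$ has a smooth metric of scalar curvature greater than $\sigma$ which agrees with $g$ near $K$.
\end{theorem}

\begin{corollary}\label{dom}
If a complete manifold of positive scalar curvature dominates $X$ with degree $d$, then so does a closed manifold of positive scalar curvature. In particular, Conjecture \ref{conj} holds in every dimension.
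\end{corollary}

Obstructions for closed manifolds can now be transferred without looking at their proofs. Here are two examples. The first rests on the recent preprint \cite{OA1} and covers all closed oriented aspherical manifolds. Recall that $X$ is \emph{rationally essential} if its fundamental class has nonzero image in $H_n(B\pi_1X;\mathbb{Q})$.

\begin{corollary}\label{sums}
Let $X$ be closed, connected and oriented, and suppose that $X\#Y$ has a complete metric of positive scalar curvature for some connected $n$-manifold $Y$.
\begin{enumerate}
\item The manifold $X$ is not rationally essential.
\item If $n\geq5$ and the universal cover of $X$ is not spin, then $X$ itself has a metric of positive scalar curvature.
\end{enumerate}
\end{corollary}

When the ends are tame, the closed manifold can be identified.

\begin{corollary}\label{doubles}
Let $N$ be a compact connected oriented manifold of dimension $n\geq5$ with nonempty boundary. If the interior of $N$ has a complete metric of positive scalar curvature, then $DN$ has a metric of positive scalar curvature.
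\end{corollary}

Our method resembles that of Chai and Wang \cite{CW}, which goes back to Gromov's $\mu$-bubbles \cite{Gr}. They minimise a capillary functional whose contact angle varies with the position, chosen so that curvature pays for its derivative, and they build separate barriers at the points where the problem degenerates. We have no boundary at the outset, so the varying quantity is a pressure $h$ in the interior, and the minimiser supplies the boundary. This boundary has mean curvature $-h$, which can be very negative. The main observation is that minimality makes a capillary functional nonnegative on all \emph{subsets} of the minimiser. Weighted by the positive part of $h$, this becomes a trace inequality which absorbs the negative mean curvature. The result involves no curvature assumption.

\begin{theorem}\label{free}
Let $(M^n,g)$, $n\geq2$, be connected, complete and non-compact. Let $K\subset M$ be compact and let $\varepsilon$ be a positive continuous function on $M$. Then there are a smooth compact connected domain $\Omega$, containing $K$ in its interior, and a smooth function $\psi\geq0$ on $\Omega$, vanishing near $K$, such that
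\[
\Delta\psi+\tfrac12|\nabla\psi|^2\leq\varepsilon\ \text{ in }\Omega,\qquad H+\partial_\nu\psi>0\ \text{ on }\partial\Omega .
\]
\end{theorem}

This gives Theorem \ref{main} for $\sigma\leq0$ by a conformal change. The pressure is a shielding function of the kind used in \cite{CL,LUY}. For $n\geq8$ the minimiser may be singular. We smooth it by Gromov's equidistant construction \cite{GrPS}, after bending it near the singular set with a potential similar to those in \cite{BW,BZ}. The bending makes the mean curvature positive where the smoothing might destroy the trace inequality.

For $\sigma>0$ we need a conformal factor which is at most one. We obtain it from a capillary graph, through the identity of Schoen and Yau \cite{SY}. Graphs with a prescribed mean curvature of the same form are used to stretch metrics in \cite{OA1,OA2}.

\medskip

The paper is arranged as follows.

Section \ref{sec:var} sets up the variational problem and derives the trace inequality. Section \ref{sec:sing} deals with singular points. Section \ref{sec:nonpos} proves Theorem \ref{free} and the case $\sigma\leq0$ of Theorem \ref{main}, and Section \ref{sec:pos} proves the case $\sigma>0$. Section \ref{sec:gen} contains the corollaries, an integral version and some remaining questions. Appendix \ref{app} records the formulas for graphs.

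\section{The variational problem}\label{sec:var}

\subsection{Notations}
We write $\nu$ for the outward unit normal of a domain and $H=\dv\nu$ for its mean curvature, so that Euclidean balls have $H>0$. The perimeter of $E$ is $P(E)$. The metric $g'=e^{2\psi/(n-1)}g$ satisfies
\begin{equation}\label{conf}
\begin{aligned}
R_{g'}&=e^{-\frac{2\psi}{n-1}}\bigl(R_g-2\Delta\psi-\tfrac{n-2}{n-1}|\nabla\psi|^2\bigr),\\
H_{g'}&=e^{-\frac{\psi}{n-1}}(H_g+\partial_\nu\psi).
\end{aligned}
\end{equation}

We use the doubling theorem of Gromov and Lawson \cite{GL} in the form given by B\"ar and Hanke \cite{BH}. If $\Omega$ is compact with $R>\sigma$ and $H>0$, then $D\Omega$ has a smooth metric with $R>\sigma$ which equals the doubled metric outside any prescribed neighbourhood of $\partial\Omega$. Thus the last sentence of Theorem \ref{main} follows from the rest.

\subsection{The functional and its minimiser}
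Let $B\subset M$ be open and let $h\in C^\infty(B)$. We call a bounded open set $\Omega_0$ of finite perimeter an \emph{$h$-bubble} if $\Sigma=\partial\Omega_0$ lies in $B$ and
\begin{equation}\label{min}
P(\Omega_0)\leq P(E)+\int_B(1_E-1_{\Omega_0})h\qquad\text{whenever } E\triangle\Omega_0\Subset B.
\end{equation}
We always take the representative for which $\Sigma$ is the support of the perimeter measure.

An $h$-bubble is an almost minimiser of perimeter, so the following standard facts apply; see \cite[Part III]{Ma}. Outside a closed singular set of dimension at most $n-8$, the hypersurface $\Sigma$ is smooth and has $H=-h$. Any sequence of blow-ups, with varying centres, subconverges to an area minimising boundary in $\R^n$, and the convergence is smooth near the regular points of the limit. A point of $\Sigma$ touched by a ball contained in $\Omega_0$ is regular, because a minimising cone in a half-space is a hyperplane.

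\begin{lemma}\label{exist}
Let $M$ be connected, complete and non-compact. Let $K$ be compact and let $\varepsilon$ be a positive continuous function. There are a smooth proper function $\rho\geq0$, numbers $\max_K\rho<\rho_-<\rho_+$, and a smooth function $h$ on $B=\{\rho_-<\rho<\rho_+\}$ such that $h\to\pm\infty$ as $\rho\to\rho_\pm$ and
\begin{equation}\label{riccati}
|\nabla h|<\tfrac14h^2+\varepsilon\qquad\text{on }\{h\geq0\}.
\end{equation}
Moreover, there is an $h$-bubble $\Omega_0$ with $\{\rho\leq\rho_-\}\subset\Omega_0\Subset\{\rho<\rho_+\}$.
\end{lemma}

\begin{proof}
By completeness we can choose $\rho$ with $|\nabla\rho|\leq1$. Fix a regular value $\rho_->\max_K\rho$ and a smooth positive function $e$ on $\R$ with $e(\rho)<\varepsilon$. For $0<\theta<1$, the solution of
\[
\mu'=\theta\bigl(\tfrac14\mu^2+e\bigr),\qquad\mu(\rho_-+1)=0,
\]
tends to $+\infty$ at a finite time $\rho_+$. This time depends continuously on $\theta$ and is unbounded as $\theta\to0$, so we can make it a regular value of $\rho$. Extend $\mu$ from $[\rho_-+1,\rho_+)$ to a smooth increasing function on $(\rho_-,\rho_+)$ which tends to $-\infty$ at $\rho_-$. Then $h=\mu(\rho)$ satisfies \eqref{riccati}.

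Let $E_0=\{\rho<\rho_0\}$ for a regular value $\rho_0\in(\rho_-,\rho_+)$. We minimise $P(E)+\int_B(1_E-1_{E_0})h$ among sets with $E\triangle E_0\Subset B$. The field $\nabla\rho/|\nabla\rho|$ has bounded divergence near $\partial B$, where $|h|\to\infty$. By the divergence theorem there is therefore an $s>0$ such that adding $\{\rho<\rho_-+s\}$ to $E$ and removing $\{\rho>\rho_+-s\}$ from it does not increase the functional. Compactness for sets of finite perimeter gives a minimiser, as in \cite{CL}.
\end{proof}

We impose no bound on $\nabla h$ where $h$ is negative. The mean curvature of $\Sigma$ already has the desired sign there.

\subsection{Rewrite of the minimising property}
Let $U\Subset B$ be an open set of finite perimeter with $\mathcal H^{n-1}(\partial U\cap\Sigma)=0$. Taking $E=\Omega_0\setminus U$ in \eqref{min} gives
\begin{equation}\label{cap}
P(U;\Omega_0)-\mathcal H^{n-1}(U\cap\Sigma)-\int_{U\cap\Omega_0}h\ \geq\ 0 .
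\end{equation}
The left side is the capillary functional of $U$ in the container $\Omega_0$, with pressure $h$ and contact angle zero.

\begin{lemma}\label{trace0}
Every Lipschitz function $\zeta\geq0$ with compact support in $B$ satisfies
\[
\int_\Sigma\zeta+\int_{\Omega_0}h\zeta\leq\int_{\Omega_0}|\nabla\zeta| .
\]
\end{lemma}

\begin{proof}
Apply \eqref{cap} to $U=\{\zeta>s\}$ for almost every $s>0$, integrate in $s$, and use the coarea formula.
\end{proof}

\section{Singular points}\label{sec:sing}

In this section we fix an $h$-bubble $\Omega_0$ and approximate it by smooth domains. The construction has two parameters, a constant $A\geq0$ and a small scale $r>0$. Constants $C,c>0$ may depend on the bubble but not on $A$ or $r$. The symbol $o(1)$ denotes a quantity which tends to zero uniformly as $r\to0$ with $A$ fixed.

\subsection{A potential near the singular set}
Call $p\in\Sigma$ \emph{$r$-regular} if, in some normal coordinates at $p$, the set $\Omega_0\cap B_r(p)$ is the part of the ball below the graph of a smooth function whose value and gradient vanish at $0$ and whose Hessian has norm at most $1/r$. Let $Z_r$ be the set of all other points of $\Sigma$. If $n\leq7$, then $Z_r$ is empty for small $r$.

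\begin{lemma}\label{pot}
For small $r$ there are smooth functions $w,\omega\geq0$ on a fixed neighbourhood of $\overline{\Omega}_0$ with the following properties.
\begin{enumerate}
\item We have $w\leq Cr^2$, $\omega\leq C$, $|\nabla w|\leq Cr\sqrt\omega$ and $\int_{\Omega_0}\omega\leq Cr^3$.
\item We have $\omega\geq c$ wherever $\dist(\cdot,Z_r)\leq3r$.
\item The trace of $\nabla^2w$ over any tangent subspace of dimension $n-1$ or $n$ is at most $-\omega+Cr^2$.
\item On compact subsets of $\Omega_0$, the functions $w$ and $\omega$ are $O(r^3)$ together with all their derivatives.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n\leq7$ take $w=\omega=0$. Let $n\geq8$, and let $\mathcal P$ be a maximal $r$-separated subset of $Z_r$. We claim that
\begin{equation}\label{count}
\#\bigl(\mathcal P\cap B_s(x)\bigr)\leq C(s/r)^{n-5}\qquad\text{for all }x\text{ and all }s\geq r.
\end{equation}
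By Cheeger and Naber \cite[Theorem 5.8]{CN}, the singular points in $\overline B_1$ of an area minimising boundary in $\R^n$ can be covered by $C_n\lambda^{6-n}$ balls of radius $\lambda/2$, for every $0<\lambda<1$. Fix $\lambda$ with $C_n\lambda\leq1$. By the compactness and smooth convergence of blow-ups, there is an $s_0>0$ such that $Z_r\cap B_s(x)$ is covered by at most $\lambda^{5-n}$ balls of radius $\lambda s$ whenever $s\leq s_0$ and $r\leq s_0s$. Iterating this down to the scale $r/s_0$ proves \eqref{count}.

Embed a compact neighbourhood of $\overline{\Omega}_0$ isometrically in a Euclidean space. Put $q_p(x)=(|x-p|^2+r^2)^{1/2}$ and
\[
w=r^{n-2}\sum_{p\in\mathcal P}q_p^{4-n},\qquad \omega=r^{n-2}\sum_{p\in\mathcal P}q_p^{2-n}.
\]
Summing \eqref{count} over dyadic annuli gives $w\leq Cr^2$, and hence $\omega\leq C$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
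r^{n-2}\sum_pq_p^{3-n}\leq\sqrt{w\omega}\leq Cr\sqrt\omega,
\end{equation}
which bounds $\nabla w$. The integral bound and (4) follow from $r^{n-2}\#\mathcal P\leq Cr^3$. For (2), keep only the nearest point of $\mathcal P$.

Finally, $|\nabla q_p|\leq1$ and $\frac12\nabla^2q_p^2=g+O(q_p)$. So the trace of $\nabla^2q_p^{4-n}$ over a $k$-plane is at most
\[
-(n-4)(k-n+2)\,q_p^{2-n}+Cq_p^{3-n}.
\]
For $k\geq n-1$, summation and \eqref{CS} give the bound $-4\omega+Cr\sqrt\omega$. This implies (3).
\end{proof}

\subsection{Smoothing the minimiser}
Write $d=\dist(\cdot,M\setminus\Omega_0)$ and $t=r^{3/2}$. Thus $r^2\ll t\ll r$.

\begin{proposition}\label{smooth}
For small $r$ there is a smooth compact domain $\Omega$, possibly disconnected, such that $\{d\geq2t\}\subset\Omega\subset\{d\geq t/2\}$ and
\begin{equation}\label{Hbound}
H\geq-h+A\omega-o(1)\qquad\text{on }\partial\Omega .
\end{equation}
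At the points of $\partial\Omega$ with $\dist(\cdot,Z_r)\geq r$ we have $\nu=-\nabla d+o(1)$.
\end{proposition}

\begin{proof}
We smooth a level set of $F=d+Aw$ inside $S=\{t/2\leq d\leq2t\}$.

\emph{Step 1: smooth supports.} Let $x\in S$, and let $p\in\Sigma$ be a nearest point. Then $p$ is regular. Push a small patch of $\Sigma$ around $p$ out of $\Omega_0$ by the normal displacement $r\dist(\cdot,p)^2$, and let $d_x$ be the distance to the new patch. The restriction of $\dist(x,\cdot)$ to this patch has a unique minimum at $p$, and it is nondegenerate. So $d_x$ is smooth near $x$, with $d_x\geq d$ and equality at $x$. At $x$ we have
\[
\Delta d_x\leq h+o(1),\qquad\nabla^2d_x\leq\tfrac4t\,g,\qquad\nabla^2d_x(\nabla d_x,\cdot)=0 .
\]
The first inequality follows from the Riccati equation, since the patch has mean curvature $-h(p)+O(r)$ at $p$. The second holds because $\dist(\cdot,p)$ touches $d_x$ from above at $x$. In particular, every eigenvalue of $\nabla^2d_x$ at $x$ is at least $\Delta d_x-4n/t$.

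Set
\[
F_x=d_x+Aw+r\dist(\cdot,x)^2,
\]
and let $e$ be the direction of $\nabla F_x$ at $x$. There $|\nabla F_x-\nabla d_x|\leq CAr$, so the number $\tau=1-\langle e,\nabla d_x\rangle^2$ is at most $CA^2r^2=o(t)$. Hence
\[
\tr_{e^\perp}\nabla^2d_x=\Delta d_x-\nabla^2d_x(e,e)\leq(1-\tau)\Delta d_x+4n\tau/t\leq h+o(1).
\]
The superlevel set of $F_x$ through $x$ has mean curvature $-\tr_{e^\perp}\nabla^2F_x/|\nabla F_x|$. By Lemma \ref{pot} it satisfies \eqref{Hbound} at $x$.

Now fix $r$. The pairs $(x,p)$ form a compact set, and $p$ stays in a compact part of the regular set. So there is a radius $0<\varrho<t$, independent of $(x,p)$, with the following properties. The function $F_x$ is smooth on $B_\varrho(x)$, its gradient there differs from $\nabla d_x(x)$ by $o(1)$, and all its level sets there satisfy \eqref{Hbound}.

\emph{Step 2: finitely many supports.} Choose a finite net $\{x_i\}$ in $S$, and write $F_i=F_{x_i}$ on $B_\varrho(x_i)$. If the net is fine enough, then
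\[
F\leq\min_iF_i\leq F+r\varrho^2/8\qquad\text{on }S .
\]
On the other hand, $F_i\geq F+r\varrho^2/4$ outside $B_{\varrho/2}(x_i)$. So $F_i$ exceeds the minimum by a fixed amount there. We add very small constants to the $F_i$, keeping this gap. By Sard's theorem we can arrange that, at each point, the functions $F_i$ which take the value $t$ have linearly independent gradients.

\emph{Step 3: rounding the corners.} Take cutoff functions $\theta_i$ supported in $B_\varrho(x_i)$ and equal to one on $B_{3\varrho/4}(x_i)$. For $s>0$ put
\[
G_s=-s\log\sum_i\theta_ie^{-F_i/s},\qquad a_i=\theta_ie^{(G_s-F_i)/s}.
\]
Then $\sum a_i=1$, and $G_s\to\min F_i$ uniformly on $S$ as $s\to0$. Up to errors which are exponentially small in $1/s$,
\[
\nabla G_s=\sum a_i\nabla F_i,\qquad
\nabla^2G_s=\sum a_i\nabla^2F_i-\frac1s\sum a_i(dF_i-dG_s)^{\otimes2}.
\]
Consider a sequence $s\to0$ and points $y_s\to y$ with $G_s(y_s)=t$, along which the weights $a_i$ converge. Only indices with $F_i(y)=t$ can have a positive limit weight. Their gradients are independent, so $\nabla G_s(y_s)$ has a nonzero limit. If two or more limit weights are positive, the corresponding gradients are not all parallel to this limit. The last sum then forces the mean curvature of $\{G_s\geq t\}$ at $y_s$ to tend to $+\infty$. If only the $i$-th limit weight is positive, the lower limit of the mean curvature is at least that of $\{F_i\geq t\}$ at $y$.

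It follows that for small $s$ the level set $\{G_s=t\}$ is smooth and satisfies \eqref{Hbound}. It lies in the interior of $S$, since $G_s-d=o(t)$. We take
\[
\Omega=\{d\geq2t\}\cup\{x\in S:G_s(x)\geq t\}.
\]
At points within $3t$ of $\Sigma$ and at distance at least $r/2$ from $Z_r$, the signed distance to $\Sigma$ is smooth with Hessian bounded by $C/r$. Near the boundary points in the last assertion, every $\nabla F_i$ which is defined is therefore $\nabla d+o(1)$. The same then holds for $\nabla G_s$.
\end{proof}

\subsection{The trace inequality on the smooth domain}

\begin{lemma}\label{trace}
Fix a compact set $B_0\subset B$, and let $\Omega$ be as in Proposition \ref{smooth}. If $\zeta\geq0$ is Lipschitz on $\Omega$, is supported in $B_0$, and vanishes where $\dist(\cdot,Z_r)\leq2r$, then
\[
\int_{\partial\Omega}\zeta+\int_\Omega(h-o(1))\zeta\leq(1+o(1))\int_\Omega|\nabla\zeta| .
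\]
The error terms do not depend on $\zeta$.
\end{lemma}

\begin{proof}
Let $\ell=r^{5/4}$ and $\Sigma^*=\{p\in\Sigma:\dist(p,Z_r)>3r/2\}$. Since $\ell\ll r$, we have inward Fermi coordinates $(p,s)\in\Sigma^*\times[0,\ell]$, in which $g$ is within a factor $1+o(1)$ of the product metric. By Proposition \ref{smooth}, in these coordinates $\Omega=\{s\geq b(p)\}$, where $0<b\leq2t$ and $|\nabla b|=o(1)$. Since $t\ll\ell$, the map
\[
\Pi(p,s)=\bigl(p,\ s+b(p)(1-s/\ell)\bigr)
\]
distorts the metric by a factor $1+o(1)$. It maps the collar onto its intersection with $\Omega$, takes $\Sigma^*$ to $\partial\Omega$, and fixes $\{s=\ell\}$.

Define $\hat\zeta=\zeta\circ\Pi$ on this collar, $\hat\zeta=\zeta$ on $\{d\geq\ell\}$, and $\hat\zeta=0$ on the rest of $\overline{\Omega}_0$. The rest lies within $3r/2+\ell$ of $Z_r$, so the definitions match, and $\hat\zeta$ vanishes near the singular set. Hence $\hat\zeta$ extends to a nonnegative Lipschitz function with compact support in $B$. Apply Lemma \ref{trace0} to $\hat\zeta$ and change variables, using that $h$ is bounded and uniformly continuous near $B_0$.
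\end{proof}

\section{Nonpositive lower bound}\label{sec:nonpos}

We first prove Theorem \ref{free}. We may assume that $K$ is connected and that $\varepsilon$ is smooth and integrable. Fix compact domains $K_1,K_2$ with $K\subset\operatorname{int}K_1$ and $K_1\subset\operatorname{int}K_2$.

\subsection{The boundary inequality}
Let $0<\vartheta<1/16$. Apply Lemma \ref{exist} to $K_2$ and $\vartheta\varepsilon$ to obtain $h$ and $\Omega_0$. For $\delta>0$ put $\eta=\max\{h+\delta,0\}$, extended by zero to $\{\rho\leq\rho_-\}$. The set $\overline{\Omega}_0\cap\{h\geq-1\}$ is compact. By \eqref{riccati} we can therefore fix $\delta$ so small that
\begin{equation}\label{eta}
|\nabla h|+\tfrac34\eta^2-h\eta<\vartheta\varepsilon\qquad\text{on }\overline{\Omega}_0\cap\{h\geq-\delta\}.
\end{equation}
From now on constants may depend on these choices, but still not on $A$ or $r$.

Let $\Omega$ be the component containing $K$ of the domain in Proposition \ref{smooth}. We may take $K_2$ connected, and then $K_2\subset\Omega$ for small $r$. Let $0\leq\chi\leq1$ be a $1/r$-Lipschitz function which is zero where $\dist(\cdot,Z_r)\leq2r$ and one where $\dist(\cdot,Z_r)\geq3r$.

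\begin{lemma}\label{robin}
There is a constant $C_1$ such that, for small $r$, the function $V=\vartheta\varepsilon+C_1\omega/r$ satisfies
\[
\int_{\partial\Omega}\chi\eta\,\phi^2\leq\frac43\int_\Omega|\nabla\phi|^2+\int_\Omega V\phi^2\qquad\text{for all }\phi\in H^1(\Omega).
\]
\end{lemma}

\begin{proof}
It is enough to treat smooth $\phi$. Apply Lemma \ref{trace} to $\zeta=\chi\eta\phi^2$, extended by zero to the other components. We have
\[
2(1+o(1))\chi\eta|\phi||\nabla\phi|\leq\tfrac43|\nabla\phi|^2+\bigl(\tfrac34+o(1)\bigr)\chi\eta^2\phi^2 .
\]
The remaining coefficient of $\phi^2$ vanishes almost everywhere outside $\{\eta>0\}$, and on that set it is at most
\[
\chi\bigl(|\nabla h|+\tfrac34\eta^2-h\eta+o(1)\bigr)+2\eta|\nabla\chi| .
\]
The first term is at most $\vartheta\varepsilon$ by \eqref{eta}. The second is at most $C_1\omega/r$ by Lemma \ref{pot}(2).
\end{proof}

\subsection{Construction of the conformal factor}

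\begin{proof}[Proof of Theorem \ref{free}]
Choose a smooth function $\beta\geq0$ on $\partial\Omega$ with $\chi\eta-\delta/4\leq\beta\leq\chi\eta$, and set
\[
Q(\phi)=\frac32\int_\Omega|\nabla\phi|^2+\int_\Omega\Bigl(2V+\frac\varepsilon4\Bigr)\phi^2-\int_{\partial\Omega}\beta\phi^2 .
\]
Lemma \ref{robin} gives
\begin{equation}\label{coercive}
Q(\phi)\geq\frac16\int_\Omega|\nabla\phi|^2+\int_\Omega\Bigl(V+\frac\varepsilon4\Bigr)\phi^2\geq\frac18\int_{\partial\Omega}\beta\phi^2 .
\end{equation}
So $Q$ is coercive, and the problem
\begin{equation}\label{pde}
\tfrac32\Delta v=\bigl(2V+\tfrac\varepsilon4\bigr)v\ \text{ in }\Omega,\qquad
\tfrac32\partial_\nu v=\beta(1+v)\ \text{ on }\partial\Omega
\end{equation}
has a unique smooth solution. Testing with its negative part shows that $v\geq0$. Put $C_2=2C_1+1$ and
\[
\psi_0=\tfrac32\log(1+v)+C_2w/r\ \geq\ 0 .
\]

\emph{The interior.} Let $\xi=\frac32\nabla\log(1+v)$. By \eqref{pde},
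\[
\dv\xi\leq2V+\tfrac\varepsilon4-\tfrac23|\xi|^2 .
\]
Also $\frac12|\nabla\psi_0|^2\leq\frac23|\xi|^2+2C_2^2|\nabla w|^2/r^2$. With Lemma \ref{pot} we obtain, for small $r$,
\begin{equation}\label{interior}
\Delta\psi_0+\tfrac12|\nabla\psi_0|^2\leq\bigl(2\vartheta+\tfrac14\bigr)\varepsilon-\frac\omega r+C\omega+Cr\leq\frac\varepsilon2 .
\end{equation}

\emph{The boundary.} We have $\eta\geq h+\delta$, and $(1-\chi)\eta\leq C\omega$ by Lemma \ref{pot}(2). So \eqref{Hbound} and \eqref{pde} give
\begin{align*}
H+\partial_\nu\psi_0&\geq-h+A\omega+\beta-C\sqrt\omega-o(1)\\
&\geq\tfrac34\delta+(A-C)\omega-C\sqrt\omega-o(1).
\end{align*}
The constant $C$ does not depend on $A$. We fix $A$ so large that $(A-C)\omega-C\sqrt\omega\geq-\delta/4$ for all values $\omega\geq0$. Then $H+\partial_\nu\psi_0>0$ for small $r$.

\emph{Near $K$.} Lemma \ref{robin} with $\phi=1$ gives $\int_{\partial\Omega}\beta\leq\int_\Omega V$. By \eqref{pde} and \eqref{coercive},
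\[
Q(v)=\int_{\partial\Omega}\beta v\leq\Bigl(\int_\Omega V\Bigr)^{1/2}\bigl(8Q(v)\bigr)^{1/2}.
\]
Therefore
\[
\frac14\int_\Omega\varepsilon v^2\leq Q(v)\leq8\int_\Omega V\leq8\vartheta\int_M\varepsilon+Cr^2 .
\]
Now let $\vartheta\to0$, choosing $r$ sufficiently small for each $\vartheta$. Then $v\to0$ in $L^2(K_2)$. By Lemma \ref{pot}(4), we can also arrange that $V$ and $C_2w/r$ tend to zero in $C^2(K_2)$. Interior estimates for \eqref{pde} show that $\psi_0\to0$ in $C^2(K_1)$.

Fix a cutoff function $0\leq\theta\leq1$ which is zero near $K$ and one outside $K_1$. By \eqref{interior}, the function $\psi=\theta\psi_0$ has all the required properties once $\vartheta$ is small.
\end{proof}

\subsection{Proof of the nonpositive case of the main theorem}

\begin{proof}[Proof of Theorem \ref{main} for $\sigma\leq0$]
Apply Theorem \ref{free} with $\varepsilon=(R_g-\sigma)/4$, and put $g'=e^{2\psi/(n-1)}g$. Then $g'=g$ near $K$. By \eqref{conf} we have $H_{g'}>0$ and
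\[
R_{g'}\geq e^{-\frac{2\psi}{n-1}}(R_g-2\varepsilon)>e^{-\frac{2\psi}{n-1}}\sigma\geq\sigma .
\]
The last step uses $\psi\geq0$ and $\sigma\leq0$.
\end{proof}

\section{Positive lower bound}\label{sec:pos}

Let $\sigma>0$ and assume that $K$ is connected. We shall deform $g$ so that it has a separating hypersurface of very small area.

First replace $g$ by $(1-s\theta)g$, where $\theta$ is zero near $K$ and one outside a compact set. For small $s>0$ the new metric is complete, and the infimum of its scalar curvature is greater than $\sigma$. So we may assume that
\[
R_g\geq\sigma+3\epsilon\qquad\text{for a constant }0<\epsilon\leq\tfrac12 .
\]
Choose smooth compact connected domains $K\Subset K_1\Subset\dots\Subset K_5$ and a smooth function $\varphi:M\to[0,5]$ such that
\[
\varphi=0\text{ on }K_2,\qquad\varphi=5\text{ outside }K_3,\qquad|\nabla\varphi|\leq\epsilon .
\]
This is possible by completeness. Embed $K_5$ isometrically in any closed $n$-manifold $\widehat M$, and extend $\varphi$ by the value $5$. The curvature of $\widehat M$ outside $K_5$ plays no role.

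\subsection{The capillary graph}
For a function $u$ on $\widehat M$ put
\[
v=(1+|\nabla u|^2)^{-1/2},\qquad Y=v\nabla u,\qquad\mathcal D(u)=\dv Y,\qquad\tilde g=g+du^2 .
\]
For large $\Lambda$ choose a diffeomorphism $\Psi$ of $\R$ with $\Psi'>0$ such that $\Psi(s)=\Lambda s$ where $\Psi\leq2$, and $\Psi(s)=5+\Lambda(s-\Lambda)$ where $\Psi\geq3$. We consider the capillary equation
\begin{equation}\label{grapheq}
\mathcal D(u)=\tan\bigl(\Psi(u)-\varphi\bigr),\qquad|\Psi(u)-\varphi|<\tfrac\pi2 .
\end{equation}
Since $Y(u)\geq0$ and $|Y|\leq1$, the function $\mathcal D=\mathcal D(u)$ of any solution satisfies
\begin{equation}\label{YD}
Y(\mathcal D)=(1+\mathcal D^2)\bigl(\Psi'(u)Y(u)-Y(\varphi)\bigr)\geq-\epsilon(1+\mathcal D^2).
\end{equation}

\begin{lemma}\label{solve}
Equation \eqref{grapheq} has a smooth solution on $\widehat M$.
\end{lemma}

\begin{proof}
Replace $\varphi$ by $s\varphi$, $0\leq s\leq1$. For $s=0$ we have the solution $u=0$. The right side is strictly increasing in $u$, so the linearised operator is invertible. It remains to prove a priori bounds, with constants that may depend on $\Lambda$.

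Let $\tau$ be the maximum of $\Psi(u)-s\varphi$. Then $\Psi^{-1}(s\varphi+\tau)$ touches $u$ from above. These comparison functions are bounded in $C^2$ for $|\tau|\leq\pi/2$, so $\tan\tau\leq C$. The minimum is treated in the same way. Hence $|u|+|\mathcal D|\leq C$.

By \eqref{jacobi} and \eqref{YD}, $\Delta_{\tilde g}v\leq Cv$. At a maximum point of $e^{ku}/v$, formula \eqref{height} therefore gives
\[
k^2(1-v^2)-Ck\leq e^{-ku}\Delta_{\tilde g}e^{ku}\leq v^{-1}\Delta_{\tilde g}v\leq C .
\]
For a large fixed $k$ this forces $v\geq\frac12$ at that point, which bounds $|\nabla u|$ everywhere. Higher estimates are standard, and the continuity method applies.
\end{proof}

\subsection{Behaviour away from the band}

\begin{lemma}\label{flat}
As $\Lambda\to\infty$, we have $u\to0$ smoothly on compact subsets of $\operatorname{int}K_2$, and $u-\Lambda\to0$ smoothly on compact subsets of $\widehat M\setminus K_3$.
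\end{lemma}

\begin{proof}
On $K_2$ we have $|u|<2/\Lambda$ and $\mathcal D(u)=\tan(\Lambda u)$. On a small ball $B_\varrho(x)\subset K_2$ consider
\[
b=\tfrac2\Lambda\exp\bigl(c\sqrt\Lambda\,(\dist(\cdot,x)^2-\varrho^2)\bigr).
\]
For a small fixed $c>0$ and large $\Lambda$ we have $|\mathcal D(\pm b)|\leq n|\nabla^2b|\leq\Lambda b$. At a positive interior maximum of $u-b$ we would get $\Lambda u\leq\mathcal D(u)\leq\Lambda b$, which is impossible. The same holds for $-u$. Hence $|u|\leq b$, so $u$ is locally $O(e^{-c'\sqrt\Lambda})$.

In particular $u$ and $\mathcal D(u)$ are locally bounded independently of $\Lambda$, and the prescribed mean curvature is increasing in $u$. The interior gradient estimate for such equations \cite{Ko,Ei} gives local bounds on $\nabla u$ independent of $\Lambda$. Elliptic estimates now show that every derivative of $u$ tends to zero, because differentiating $\tan(\Lambda u)$ costs only powers of $\Lambda$.

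The function $u-\Lambda$ satisfies the same equation outside $K_3$.
\end{proof}

\subsection{Proof of the positive case of the main theorem}

\begin{proof}[Proof of Theorem \ref{main} for $\sigma>0$]
On $K_5$ put $g'=v^{2/(n-1)}\tilde g$. By \eqref{conf}, \eqref{graphid} and \eqref{YD},
\[
v^{\frac2{n-1}}R_{g'}\geq R_g+\mathcal D^2+2Y(\mathcal D)\geq R_g-2\epsilon\geq\sigma+\epsilon .
\]
Since $v\leq1$ and $\sigma>0$, it follows that $R_{g'}>\sigma$. Now multiply $u$ by a fixed cutoff function which is zero near $K$ and one outside $K_1$, and redefine $v$, $\tilde g$ and $g'$ accordingly. Then $g'=g$ near $K$. By Lemma \ref{flat}, $g'\to g$ smoothly on fixed neighbourhoods of $K_1$ and $\partial K_4$. In particular, $R_{g'}>\sigma$ still holds for large $\Lambda$.

For $1<s<\Lambda-1$ we have $K_2\subset\{u<s\}\subset K_3$. The hypersurface area element of $g'$ is $v$ times that of $\tilde g$. Also $|du|_{\tilde g}\leq1$ and $v\,dV_{\tilde g}=dV_g$. The coarea formula gives
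\[
\int_1^{\Lambda-1}P_{g'}(\{u<s\})\,ds\leq\Vol_g(K_3).
\]
So one of these sets has perimeter $O(1/\Lambda)$.

Choose $0<\delta<1$ with $\delta\Vol_{g'}(K_4)\leq1/\Lambda$, and let $\Omega_0$ minimise
\[
P_{g'}(E)-\delta\Vol_{g'}(E)\qquad\text{among }K_1\subset E\subset K_4 .
\]
Then $P_{g'}(\Omega_0)=O(1/\Lambda)$. The two obstacles are smooth, and $g'$ converges smoothly near their boundaries. So $\Omega_0$ is an almost minimiser of perimeter there, with constants independent of $\Lambda$. If $\partial\Omega_0$ met $\partial K_1$ or $\partial K_4$, the lower density estimate would bound its perimeter from below independently of $\Lambda$. Hence it meets neither when $\Lambda$ is large.

Thus $\Omega_0$ is an $h$-bubble for $g'$, with $h=-\delta$ and $B=\operatorname{int}K_4\setminus K_1$. Proposition \ref{smooth} with $A=0$ gives a smooth domain containing $K$ in its interior, with $H_{g'}\geq\delta/2$. Its component containing $K$ is the required $\Omega$.
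\end{proof}

\section{Applications and generalizations}\label{sec:gen}

\subsection{Domination}

\begin{proof}[Proof of Corollary \ref{dom}]
Let $f:M\to X$ have degree $d$. We may assume that $M$ is non-compact. Choose a smooth compact domain outside whose interior $f$ is locally constant. Its complement has finitely many components. We join the corresponding values of $f$ to a point $x_0$ by paths, and run through these paths in an exterior collar. This makes $f=x_0$ outside a compact set $K$ and does not change the degree.

Theorem \ref{main} with $\sigma=0$ gives a closed connected oriented manifold $D\Omega$ of positive scalar curvature. Map its first half to $X$ by $f$ and its second half to $x_0$. This map has degree $d$.
\end{proof}

The same proof applies when $X$ is a connected oriented pseudomanifold.

\begin{proof}[Proof of Corollary \ref{sums}]
If $Y$ is orientable, then $X\#Y$ dominates $X$ with degree one. Otherwise its orientation cover does, since that cover has $X$ as a connected summand. By Corollary \ref{dom} there is a map $M'\to X$ of degree one, where $M'$ is closed, connected and oriented and has positive scalar curvature.

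By \cite[Theorem 1.1]{OA1}, no such $M'$ is rationally essential. The composition $M'\to X\to B\pi_1X$ factors up to homotopy through $B\pi_1M'$, so $X$ is not rationally essential either. This is (1).

For (2) we use the theorem of Stolz and Jung; see \cite{Fu}. Let $X$ be closed, connected and oriented, of dimension $n\geq5$, with non-spin universal cover. The theorem says that $X$ has a metric of positive scalar curvature if its class in $H_n(B\pi_1X;\mathbb Z)$ is represented by a closed oriented manifold of positive scalar curvature. The manifold $M'$ is such a representative.
\end{proof}

\subsection{Tame ends}

\begin{proof}[Proof of Corollary \ref{doubles}]
Let $M=\operatorname{int}N$, and let $K$ be the complement in $N$ of an open collar of the boundary. Take $\Omega$ from Theorem \ref{main} with $\sigma=0$. After rounding corners,
\[
(M\times\R)\setminus(K\times[-1,1])\cong DN\times\R .
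\]
The hypersurface $\partial(\Omega\times[-2,2])\cong D\Omega$ separates the two ends of this product.

We now use a consequence of the surgery theorem for positive scalar curvature; see \cite{Ra}. Let $W$ be closed, connected and oriented, of dimension at least five. If a closed embedded hypersurface separating the two ends of $W\times\R$ admits a metric of positive scalar curvature, then so does $W$. We apply this to $W=DN$.
\end{proof}

\subsection{Integral lower bounds}
Theorem \ref{free} has no curvature hypothesis, so it also transfers integral inequalities without changing the constant. Let $\|X\|$ be the simplicial volume, and let $R^-=\max\{-R,0\}$.

\begin{theorem}\label{integral}
Let $n\geq3$. Suppose that $\int_W(R^-)^{n/2}\geq a\|W\|$ for every closed connected oriented Riemannian $n$-manifold $W$, where $a>0$. If a complete manifold $(M,g)$ dominates $X$ with degree $d$, then
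\[
\int_M(R_g^-)^{n/2}\geq a\,|d|\,\|X\| .
\]
\end{theorem}

According to the preprint \cite{OA2}, the hypothesis holds for some $a=a_n>0$.

\begin{proof}
We may assume that $M$ is non-compact and, as above, that $f=x_0$ outside a compact set $K$. Apply Theorem \ref{free} and put $g'=e^{2\psi/(n-1)}g$. The conformal factor cancels from the integral, so \eqref{conf} gives
\[
\int_\Omega(R_{g'}^-)^{n/2}\,dV_{g'}\leq\int_M(R_g^-+2\varepsilon)^{n/2}\,dV_g .
\]
Since $H_{g'}>0$, Miao's corner smoothing \cite{Mi} applies to the doubled metric. It gives smooth metrics on $D\Omega$ which converge to it uniformly, agree with it outside shrinking neighbourhoods of $\partial\Omega$, and have a uniform lower scalar curvature bound. Hence
\[
a\|D\Omega\|\leq2\int_M(R_g^-+2\varepsilon)^{n/2}\,dV_g .
\]
Using $f$ on both halves gives a map $D\Omega\to X\vee X$ which takes the fundamental class to $d([X_1]-[X_2])$. By Gromov's mapping theorem and the additivity of simplicial volume under connected sums \cite{GrV}, this class has norm $2|d|\|X\|$. So $\|D\Omega\|\geq2|d|\|X\|$. Finally let $\varepsilon\to0$ in $L^{n/2}(M)$.
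\end{proof}

\subsection{Unsolved cases}
Our construction needs the strict inequality $R_g>\sigma$. We do not know which complete manifolds with $R_g\geq\sigma$ have closed extensions with $R\geq\sigma$. Theorem \ref{main} also gives no control on the topology of $\Omega\setminus K$. In Corollary \ref{doubles} this topology is removed by surgery, and that step is not available in dimension four.

\appendix
\section{Scalar curvature of a graph}\label{app}

We keep the notation of Section \ref{sec:pos}. The graph of $u$ in $\widehat M\times\R$ has induced metric $\tilde g$, unit normal $\mathbf n=(-Y,v)$ and mean curvature $-\mathcal D$. Let $\mathrm{II}$ be its second fundamental form. The height function satisfies
\begin{equation}\label{height}
|du|_{\tilde g}^2=1-v^2,\qquad\Delta_{\tilde g}u=v\mathcal D .
\end{equation}
Vertical translation preserves the mean curvature. Its normal speed is $v$, and its tangential part projects to $vY$. Hence
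\begin{equation}\label{jacobi}
\Delta_{\tilde g}v+\bigl(|\mathrm{II}|^2+\Ric_g(Y,Y)\bigr)v=-v\,Y(\mathcal D).
\end{equation}
The Gauss equation reads $R_{\tilde g}=R_g-2\Ric_g(Y,Y)+\mathcal D^2-|\mathrm{II}|^2$. Eliminating the Ricci term gives the identity of \cite{SY} in the form we need:
\begin{equation}\label{graphid}
\begin{aligned}
&R_{\tilde g}-2\Delta_{\tilde g}\log v-|d\log v|_{\tilde g}^2\\
&\qquad=R_g+\mathcal D^2+2Y(\mathcal D)+|\mathrm{II}|^2+|d\log v|_{\tilde g}^2 .
\end{aligned}
\end{equation}

\end{document}
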